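\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gfd}{gfd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\fg}{\mathfrak g}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exmp}[equation]{Example}

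\title{Donkin subgroups and complete reducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A connected reductive subgroup of a connected reductive group in positive
characteristic is a Donkin subgroup if restriction to it preserves the class
of modules with a good filtration. We prove that the connected centralizer of
a completely reducible subgroup of a possibly non-connected reductive group
is always a Donkin subgroup. When the characteristic is good for both groups,
we determine all Donkin subgroups by an inequality on weights. We also show
that $H$ is a Donkin subgroup of $G$ if and only if $k[G/H]$ has a good
filtration.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $G$ be a connected reductive group over an algebraically closed field $k$
of characteristic $p>0$. A \emph{good filtration} of a $G$-module is an
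exhaustive ascending filtration whose factors are dual Weyl modules. A
connected reductive subgroup $H$ of $G$ is called a \emph{Donkin subgroup} if
every $G$-module with a good filtration has a good filtration as an
$H$-module. In the same way, we call a homomorphism $H\to G$ of connected
reductive groups \emph{Donkin} if pullback along it has this property. For
such $H$, the dimension of the space of $H$-invariants in a dual Weyl module
for $G$ can be read off from its character, just as in characteristic $0$.

The problem of deciding which subgroups are Donkin has been approached one
family at a time. Levi subgroups and the diagonal in $G\times G$ are Donkin, by
work of Donkin \cite{Do} and Mathieu \cite{Ma}. Brundan \cite{Br} conjectured
the same for centralizers of graph automorphisms, and for centralizers of
involutions when $p\neq2$. The case-by-case proof was completed by van der
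Kallen \cite{vdK}. In their work on the local Langlands correspondence,
Fargues and Scholze \cite[\S VIII.5]{FS} treated the connected fixed point
group of a finite \emph{solvable} group of automorphisms of order prime to
$p$. Our first result needs neither solvability nor any condition on the
order. It uses Serre's notion of complete reducibility, which we recall in
Section \ref{sec:prelims}.

\begin{ThmA}[Theorem \ref{thm:centralizer}]
Let $G$ be a reductive group, not necessarily connected, and let $\Gamma$ be a
$G$-completely reducible subgroup. Then $C_G(\Gamma)^0$ is a Donkin subgroup
of $G^0$.
\end{ThmA}

In good characteristic we solve the problem completely. Call a homomorphism
$\SL_2\to G$ \emph{optimal} if the weights of the diagonal torus of $\SL_2$
on $\Lie(G)$ are at most $2p-2$. These homomorphisms were studied by Seitz
\cite{Seitz}, who calls them good, and by McNinch \cite{Mc2}.

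\begin{ThmB}[Theorem \ref{thm:good}]
Let $f\colon H\to G$ be a homomorphism of connected reductive groups, and
suppose $p$ is good for $H$ and for $G$. Then $f$ is Donkin if and only if
$f\circ\varphi$ is optimal for every optimal $\varphi\colon\SL_2\to H$.
\end{ThmB}

The condition is a finite list of inequalities, one for each orbit of elements
$e\in\Lie(H)$ with $e^{[p]}=0$. In particular, optimal $\SL_2$-subgroups are
Donkin in every good characteristic. Hague and McNinch \cite{HM} proved this
for classical groups; to our knowledge it was open in general for the
exceptional groups. Further families of Donkin subgroups appear in \cite{HM}
and \cite{AH}.

It is well known that $k[G/H]$ has a good filtration when $H$ is a Donkin
subgroup. We prove the converse, with no restriction on $p$.

\begin{ThmC}[Theorem \ref{thm:homogeneous}]
A connected reductive subgroup $H$ of a connected reductive group $G$ is a
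Donkin subgroup if and only if the $G$-module $k[G/H]$ has a good filtration.
\end{ThmC}

Our starting point is an argument of Bate, Herpel, Martin and R\"ohrle
\cite[Lem.\ 2.11, Lem.\ 2.13]{BHMR}. An optimal destabilizing parabolic
subgroup is canonical, so it contains every subgroup that centralizes the
object being destabilized, including subgroups which meet the other components
of $G$. If such a subgroup is completely reducible, then the optimal
cocharacter can be moved into its centralizer. In \cite{BHMR} this serves to
shrink the ambient group when testing complete reducibility. We apply it to
unipotent subgroup \emph{schemes} of $C_G(\Gamma)^0$, and we use the resulting
cocharacters to show that certain cohomology classes are nilpotent. The finite
generation theorem of Touz\'e and van der Kallen \cite{TvdK} then bounds the
good filtration dimension of all restricted dual Weyl modules at once. Finally,
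an idea of Mazorchuk and Ovsienko \cite{MO} shows that this dimension grows
linearly on tensor powers, so the bound must be zero.

\section{Preliminaries}
\label{sec:prelims}

\subsection{Notation}
Algebraic groups are affine and smooth over $k$, and subgroups are closed.
When smoothness is not assumed we speak of subgroup schemes. Modules are
rational and of at most countable dimension. The letters $G$ and $H$ denote
reductive groups, which are connected unless we say otherwise. We write $Y(G)$
for the set of cocharacters of $G$. For a dominant weight $\omega$, the Weyl
module and the dual Weyl module of highest weight $\omega$ are $\Delta(\omega)$
and $\nabla(\omega)$.

\subsection{Complete reducibility and optimal cocharacters}
In this subsection $G$ need not be connected. For $\lambda\in Y(G)$, let
$P_\lambda$ be the subgroup of those $g\in G$ for which
\[
c_\lambda(g):=\lim_{a\to0}\lambda(a)g\lambda(a)^{-1}
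\]
exists. Then $P_\lambda=U_\lambda\rtimes L_\lambda$, where $U_\lambda$ is the
kernel of $c_\lambda$ and $L_\lambda$ is the centralizer of $\lambda$. The
subgroup schemes defined by the same conditions are smooth
\cite[Prop.\ 2.1.8]{CGP}. We write $P_\lambda(H)$ for the corresponding subgroup
of another group $H$. A subgroup $\Gamma$ of $G$ is \emph{$G$-completely
reducible} ($G$-cr) if, whenever $\Gamma\subseteq P_\lambda$, there is
$u\in U_\lambda$ with $\Gamma\subseteq L_{u\cdot\lambda}$; see \cite{Serre} and
\cite[\S6]{BMR}.

Linearly reductive subgroups are $G$-cr, and centralizers of $G$-cr subgroups
are reductive \cite[Lem.\ 2.6, Cor.\ 3.17, \S6]{BMR}. Fix an embedding
$G\subseteq\GL(V)$. A tuple in $\Gamma^n$ is \emph{generic} if it generates the
same subalgebra of $\End(V)$ as $\Gamma$. The subgroup $\Gamma$ is $G$-cr exactly
when a generic tuple has closed orbit in $G^n$ under conjugation
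\cite[Thm.\ 2.5]{BHMR}. In particular, complete reducibility is preserved by
algebraically closed extensions of $k$.

Choose a maximal torus $T$ and a positive definite $N_G(T)$-invariant rational
form $(\, ,)$ on $Y(T)\otimes\mathbb Q$. By conjugation we obtain a form for
every maximal torus, and a $G$-invariant norm on $Y(G)$. For a non-zero vector
$w$ in a $G$-module, let $m(w,\lambda)$ be the least weight of $\lambda$
occurring in $w$. This number is unchanged if $\lambda$ is replaced with a
$P_\lambda$-conjugate. The vector $w$ is \emph{unstable} if $m(w,\lambda)>0$ for
some $\lambda$. In that case, a non-zero $\lambda$ is \emph{optimal} for $w$ if it
maximizes $m(w,\lambda)/\|\lambda\|$.

\begin{thm}[Kempf \cite{Kempf}]
\label{thm:kempf}
Every unstable vector $w$ has an optimal cocharacter $\lambda$. The
$P_\lambda$-conjugates of $\lambda$ are optimal for $w$, and the stabilizer of
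$w$ in $G(k)$ is contained in $P_\lambda$.
\end{thm}

Kempf considers connected groups, and shows that the indivisible optimal
cocharacters form one $P_\lambda^0$-orbit. This gives the last assertion in
general: if $g$ fixes $w$, then $g\cdot\lambda=h\cdot\lambda$ for some
$h\in P_\lambda^0$, so $g\in hL_\lambda$.

\subsection{Good filtrations}
We call a module \emph{good} if it has a good filtration. The \emph{good
filtration dimension} of a non-zero $G$-module $M$ is
\[
\gfd_G M=\sup\{i\mid \HH^i(G,M\otimes\nabla(\omega))\neq0
\text{ for some dominant }\omega\}.
\]
It is the least length of a right resolution of $M$ by good modules, and it is
zero exactly when $M$ is good; see \cite{FP} and \cite[II.4.16]{Jantzen}. It is
unaffected by passing to the derived group or to a central cover. Tensor
products of good modules are good, and Levi subgroups are Donkin \cite{Ma}.
Hence
\begin{equation}
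\label{eq:subadd}
\gfd_G(M\otimes N)\leq\gfd_GM+\gfd_GN.
\end{equation}
The $G\times G$-module $k[G]$ is good \cite[II.4.20]{Jantzen}. So $k[G]$ is good
for the action of $G$ by conjugation, and also for conjugation twisted by an
automorphism.

Let $U$ be the unipotent radical of a Borel subgroup of $G$. The algebra
$k[G/U]$ is finitely generated and is the direct sum of all the
$\nab(\omega)$, each occurring once \cite{Gr}. Set
\[
X_G=\Spec k[G/U].
\]
Then $\gfd_GM$ is finite if and only if $\HH^i(G,M\otimes k[X_G])=0$ for large
$i$.

If $K$ is a subgroup scheme of an algebraic group $J$ and $J/K$ is affine, then
\begin{equation}
\label{eq:shapiro}
\HH^*(J,M\otimes\ind_K^JW)\cong\HH^*(K,M\otimes W)
\end{equation}
for all $J$-modules $M$ and $K$-modules $W$ \cite[I.3.6, I.4.6, I.5.13]{Jantzen}.

\begin{thm}[{\cite[Thm.\ 1.1]{TvdK}}]
\label{thm:cfg}
If $G$ acts on a finitely generated commutative $k$-algebra $A$, then the
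$k$-algebra $\HH^*(G,A)$ is finitely generated.
\end{thm}

We need the following standard consequence, cf.\ \cite[\S1]{TvdK}.

\begin{cor}
\label{cor:finite}
Let $A$ be as in Theorem \ref{thm:cfg}, and let $N$ be a finitely generated
$A$-module with a compatible $G$-action. If $\gfd_GA$ is finite, then so is
$\gfd_GN$.
\end{cor}

\begin{proof}
Put $A'=A\otimes k[X_G]$ and $N'=N\otimes k[X_G]$. Theorem \ref{thm:cfg}, applied
to the square-zero extension $A'\oplus N'$, shows that $\HH^*(G,N')$ is a
finitely generated module over $\HH^*(G,A')$. This ring vanishes in large
degrees, so the module does too.
\end{proof}

\section{Tensor powers}
\label{sec:tensor}

Let $\tau$ be a Chevalley anti-involution of $H$. It defines an exact duality
$M\mapsto M^\tau$ on finite-dimensional $H$-modules which fixes every tilting
module up to isomorphism \cite[II.2.12, II.E]{Jantzen}. The module
$M^\theta:=(M^\tau)^*$ is the twist of $M$ by an involutive automorphism of $H$,
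so $\gfd_HM^\theta=\gfd_HM$. The next lemma is a version of a result of
Mazorchuk and Ovsienko \cite{MO} on algebras with a duality. We include the
argument.

\begin{lem}
\label{lem:MO}
Let $M\neq0$ be a finite-dimensional $H$-module. Then $\gfd_HM$ is finite, and
$\gfd_H(M\otimes M^\theta)=2\gfd_HM$.
\end{lem}

\begin{proof}
There are no higher extensions between tilting modules. By induction on
highest weights, they generate the bounded derived category of
finite-dimensional modules. So this category is equivalent to the homotopy
category of bounded complexes of tilting modules. Represent $M$ by such a
complex $C$. After removing contractible summands, we may assume that the
differentials lie in the radical of the category: none of their components
between indecomposable summands is an isomorphism.

Let $d\geq0$ be maximal with $C^d\neq0$, and let $\partial\colon C^{d-1}\to C^d$
be the differential. The terms of $C$ are good, so $\gfd_HM\leq d$. The complex
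$C^\tau$ lies in degrees $\geq-d$, and $C[2d]$ lies in degrees $\leq-d$. Hence
$\Ext^{2d}_H(M^\tau,M)$ is the quotient of $\Hom_H((C^d)^\tau,C^d)$ by the maps of
the form $\partial a+b\partial^\tau$. These maps lie in the radical, whereas an
isomorphism $(C^d)^\tau\to C^d$ does not. Therefore
\[
\HH^{2d}(H,M\otimes M^\theta)=\Ext_H^{2d}(M^\tau,M)\neq0 .
\]
By \eqref{eq:subadd}, we get
$2d\leq\gfd_H(M\otimes M^\theta)\leq2\gfd_HM\leq2d$.
\end{proof}

\begin{prop}
\label{prop:powers}
Let $M\neq0$ be a finite-dimensional $H$-module. Then
$\gfd_HM^{\otimes m}=m\gfd_HM$ for all $m\geq1$.
\end{prop}

\begin{proof}
Put $d=\gfd_HM$ and $N=M\otimes M^\theta$. Two applications of Lemma
\ref{lem:MO} give $\gfd_H(N\otimes N^\theta)=4d$. As
$N\otimes N^\theta\cong M^{\otimes2}\otimes(M^{\otimes2})^\theta$, a third gives
$\gfd_HM^{\otimes2}=2d$. By induction the result holds for powers of $2$. For
general $m$, choose a power $q\geq m$ of $2$. Then \eqref{eq:subadd} yields
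$qd\leq\gfd_HM^{\otimes m}+(q-m)d\leq qd$.
\end{proof}

\begin{cor}
\label{cor:bounded}
Let $f\colon H\to G$ be a homomorphism. If $\gfd_Hk[X_G]$ is finite, then $f$ is
Donkin.
\end{cor}

\begin{proof}
Put $b=\gfd_Hk[X_G]$. Each dual Weyl module for $G$ is a summand of $k[X_G]$, so
$\gfd_HN\leq b$ for every finite-dimensional good $G$-module $N$. If $M$ is a dual
Weyl module for $G$, then all $M^{\otimes m}$ are good for $G$. So
$m\gfd_HM\leq b$ for all $m$, and $\gfd_HM=0$.
\end{proof}

\section{A criterion in terms of cocharacters}
\label{sec:criterion}

\begin{defn}
Let $K$ be a subgroup scheme of $G$. We say that $\lambda\in Y(G)$
\emph{controls $K$ in $G$} if $\lim_{a\to0}\lambda(a)\cdot x$ exists for every
$x\in X_G(k)$ whose stabilizer scheme contains $K$.
\end{defn}

Optimal cocharacters provide examples.

\begin{lem}
\label{lem:control}
Let $K$ be a subgroup scheme of $G$ and let $w$ be an unstable vector in a
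$G$-module. Suppose that $m(w,\nu)\geq0$ for all $\nu\in Y(G)$ with
$K\subseteq P_\nu$. Then every optimal cocharacter $\lambda$ for $w$ controls $K$
in $G$.
\end{lem}

\begin{proof}
Finitely many of the summands of $k[X_G]$ generate this algebra. So $X_G$ embeds
as a closed subvariety of a finite direct sum of Weyl modules. On the dense
subset $G/U$, the map to a summand $\Delta(\omega)$ is $gU\mapsto gv_\omega$,
where $v_\omega$ is a highest weight vector. Hence it sends $X_G$ into the closed
cone $G\cdot kv_\omega$. It therefore suffices to prove that
$m(v,\lambda)\geq0$ for every non-zero $K$-fixed vector $v$ in such a cone.

The stabilizer scheme of the line $kv$ is a smooth parabolic subgroup $Q$
\cite[II.8.5]{Jantzen}, and $K\subseteq Q$. Choose a maximal torus $T$ of $G$ in
$P_\lambda\cap Q$. Replacing $\lambda$ with a $P_\lambda$-conjugate, we may assume
$\lambda\in Y(T)$. Let $\chi$ be the weight of $T$ on $kv$, and choose
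$\nu\in Y(T)$ such that $(\nu,-)$ is a positive multiple of $\chi$. Then
$Q=P_\nu$, so $m(w,\nu)\geq0$. It follows that
$m(w,n\lambda+\nu)\geq m(w,n\lambda)$ for all $n\geq1$. If $(\nu,\lambda)<0$, then
$\|n\lambda+\nu\|<\|n\lambda\|$ for large $n$, contrary to the optimality of
$\lambda$. Thus $m(v,\lambda)=\langle\chi,\lambda\rangle\geq0$.
\end{proof}

Let an algebraic group $J$ act on an affine variety $X$, and let
$z\in\HH^n(J,k[X])$. Suppose $\rho\colon K\to J$ is a homomorphism of affine group
schemes, and $K$ fixes $x\in X(k)$. Restriction along $\rho$ followed by
evaluation at $x$ gives a class
\[
z(\rho,x)\in\HH^n(K,k).
\]
We use the same notation after extending the field. The next lemma is a
detection result in the spirit of Quillen \cite{Quillen}.

\begin{lem}
\label{lem:detect}
Let a connected unipotent group $U$ act on an affine variety $X$, and let
$z\in\HH^*(U,k[X])$ be a non-nilpotent homogeneous class of even degree. Then there
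are an algebraically closed extension $k'$ of $k$, a point $x\in X(k')$ and a
subgroup scheme $\iota\colon K\hookrightarrow U_{k'}$ fixing $x$ such that
$z(\iota,x)\neq0$.
\end{lem}

\begin{proof}
For a $U$-equivariant $k[X]$-module $N$, put $h(N)=\HH^*(U,N)[z^{-1}]$. The functor
$h$ commutes with direct limits and takes short exact sequences to long exact
sequences. Choose a $U$-stable ideal $I$ maximal subject to $h(k[X]/I)\neq0$, and
put $A=k[X]/I$.

If an equivariant $A$-module $N$ is killed by a non-zero $U$-stable ideal $I'$ of
$A$, then $h(N)=0$, because $h(N)$ is a module over the zero ring $h(A/I')$. The
minimal primes of $A$ are $U$-stable, since $U$ is connected. Some product of them
is zero, so $A$ has a finite $U$-stable filtration in which each factor is killed
by a minimal prime. As $h(A)\neq0$, one of these primes is zero. So $A$ is a
domain.

For $0\neq a\in A^U$, the module $A[a^{-1}]/A$ is a direct limit of modules killed
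by powers of $a$. Hence $h(A[a^{-1}])=h(A)$. Let $F$ be the fraction field of
$A^U$ and put $A'=A\otimes_{A^U}F$. Passing to the limit, we get $h(A')\neq0$, and
we have $(A')^U=F$. Let $k'$ be an algebraic closure of $F$, and put
$A''=A'\otimes_Fk'$. By flat base change, $z$ is not nilpotent in
$\HH^*(U_{k'},A'')$, and the ring of invariants of $A''$ is $k'$.

Every non-zero $U_{k'}$-stable ideal of $A''$ contains a non-zero invariant, so it
is the unit ideal. Choose a $k'$-point $x$ of $\Spec A''$, with stabilizer scheme
$K$. Considering the ideals of the closure and of the boundary of the orbit of
$x$, we see that $\Spec A''=U_{k'}/K$. By \eqref{eq:shapiro}, restriction to $K$
followed by evaluation at $x$ is an isomorphism
$\HH^*(U_{k'},A'')\to\HH^*(K,k')$. The result follows.
\end{proof}

\begin{lem}
\label{lem:limit}
Let $H$ act on an affine variety $X$ and let $z\in\HH^n(H,k[X])$. Let
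$\lambda\in Y(H)$, and let $\rho\colon K\to P_\lambda(H)$ be a homomorphism such that
$K$ fixes $x\in X(k)$. Suppose $x_0=\lim_{a\to0}\lambda(a)\cdot x$ exists. Then $K$
fixes $x_0$ when acting through $c_\lambda\circ\rho$, and
$z(c_\lambda\circ\rho,x_0)=z(\rho,x)$.
\end{lem}

\begin{proof}
The pairs $\lambda(a)\cdot(\rho,x)$ extend to a family $(\rho_a,x_a)$ over
$\mathbb A^1=\Spec k[t]$, with value $(c_\lambda\circ\rho,x_0)$ at $0$. The section
$x_a$ is fixed by $K$ over $\mathbb A^1\setminus\{0\}$, hence over $\mathbb A^1$.
Pulling back $z$ along the family, we obtain an element of
$\HH^n(K,k[t])=\HH^n(K,k)\otimes k[t]$ whose value at $a$ is $z(\rho_a,x_a)$. The
group $H(k)$ acts trivially on $\HH^*(H,k[X])$. So this polynomial is constant on
$k^*$, and therefore constant.
\end{proof}

We can now prove our criterion.

\begin{thm}
\label{thm:criterion}
Let $f\colon H\to G$ be a homomorphism. Suppose the following holds over every
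algebraically closed extension of $k$. For each non-trivial subgroup scheme $K$ of
a connected unipotent subgroup of $H$, there is $\lambda\in Y(H)$ such that
\begin{itemize}
\item[(i)] $K\subseteq P_\lambda(H)$, and the group scheme $K\cap U_\lambda(H)$ is
non-trivial;
\item[(ii)] $\lambda$ controls $K$ in $H$, and $f\circ\lambda$ controls $f(K)$ in $G$.
\end{itemize}
Then $f$ is Donkin.
\end{thm}

\begin{proof}
Let $H$ act diagonally on $X=X_G\times X_H$. By Corollary \ref{cor:bounded}, it is
enough to show that $\HH^i(H,k[X])=0$ for large $i$. The ring $\HH^*(H,k[X])$ is
graded commutative, and it is finitely generated by Theorem \ref{thm:cfg}. So we
need only show that each homogeneous class $z$ of positive even degree is
nilpotent.

Suppose $z$ is not nilpotent. Let $B=TU$ be a Borel subgroup of $H$. We have
\[
\HH^*(H,k[X])=\HH^*(B,k[X])=\HH^*(U,k[X])^T
\]
by \cite[II.4.7]{Jantzen}, so $z$ remains non-nilpotent on $U$. By Lemma
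\ref{lem:detect}, after enlarging $k$ we find a subgroup scheme
$\iota\colon K\hookrightarrow U$ and a $K$-fixed point $x$ with $z(\iota,x)\neq0$.

Choose a finite-dimensional subspace $E$ of $k[H]$ that generates $k[H]$ and is
stable under conjugation. Put $E'=\iota^*(E)\subseteq k[K]$. Let $\mathcal S$ be the
set of pairs $(\rho,y)$ with the following properties: $\rho\colon K\to H$ is a
homomorphism into a connected unipotent subgroup, $\rho^*(E)\subseteq E'$, the
point $y\in X(k)$ is fixed by $\rho(K)$, and $z(\rho,y)\neq0$. We regard
$\mathcal S$ as a subset of the affine $H$-variety $\Hom_k(E,E')\times X$. It
contains $(\iota,x)$. Choose $(\rho,y)\in\mathcal S$ whose $H$-orbit has the least
possible dimension.

Since $z(\rho,y)$ is non-zero and has positive degree, $\rho(K)$ is non-trivial. Let
$\lambda$ be the cocharacter given by the hypothesis for $\rho(K)$. By (ii), the
limit $y_0=\lim_{a\to0}\lambda(a)\cdot y$ exists. By (i), the homomorphism
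$\rho_0=c_\lambda\circ\rho$ is defined, and its kernel is strictly larger than that
of $\rho$. Thus $(\rho_0,y_0)$ lies in the closure of the orbit of $(\rho,y)$, but
not in the orbit itself. So its orbit has smaller dimension.

It remains to check that $(\rho_0,y_0)\in\mathcal S$. Let $U'$ be a maximal connected
unipotent subgroup containing $\rho(K)$. The intersection $U'\cap P_\lambda(H)$ is a
product of root groups, so it is smooth and connected. Its image under $c_\lambda$ is
a connected unipotent subgroup containing $\rho_0(K)$. The inclusion
$\rho^*(E)\subseteq E'$ passes to the limit, and the other conditions hold by Lemma
\ref{lem:limit}. This contradicts the choice of $(\rho,y)$.
\end{proof}

\section{Centralizers}
\label{sec:centralizers}

In this section $G$ need not be connected.

\begin{thm}
\label{thm:centralizer}
Let $\Gamma$ be a $G$-completely reducible subgroup of $G$. Then $H=C_G(\Gamma)^0$
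is a Donkin subgroup of $G^0$.
\end{thm}

\begin{proof}
The group $H$ is reductive. We verify the hypothesis of Theorem
\ref{thm:criterion} for the inclusion $H\to G^0$. Our assumptions are preserved by
algebraically closed field extensions, so it suffices to work over $k$.

Let $K$ be a non-trivial subgroup scheme of a connected unipotent subgroup of $H$.
Embed $G$ in $\GL(V)$. Let $D$ be the smallest subspace of $\End(V)$ through which
the morphism $K\to\End(V)$, $g\mapsto g-1$, factors. Then $D\neq0$. Let
$w\in\End(V)^r$ be an ordered basis of $D$, with $G$ acting by conjugation. For
$\nu\in Y(G)$, we have
\begin{equation}
\label{eq:w}
K\subseteq P_\nu\iff m(w,\nu)\geq0,\qquad
K\subseteq U_\nu\iff m(w,\nu)>0.
\end{equation}
Now $K$ lies in the unipotent radical of a Borel subgroup of $H$, so $w$ is unstable.
Since $H$ is reduced, $D$ lies in the span of the elements $h-1$ with $h\in H(k)$.
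Hence $\Gamma$ fixes $w$.

Let $\lambda\in Y(G)$ be optimal for $w$. Then $\Gamma\subseteq P_\lambda$, by Theorem
\ref{thm:kempf}. As $\Gamma$ is $G$-cr, some $U_\lambda$-conjugate of $\lambda$
centralizes $\Gamma$. This conjugate is again optimal, so we may assume
$\lambda\in Y(H)$. Then $\lambda$ is also optimal for $w$ among the cocharacters of
$H$, with respect to the restricted norm. Condition (i) of Theorem
\ref{thm:criterion} holds because $K\subseteq U_\lambda(H)$, by \eqref{eq:w}.
Condition (ii) follows from \eqref{eq:w} and Lemma \ref{lem:control}, applied to $H$
and to $G^0$.
\end{proof}

The next result removes the solvability assumption from the theorem of Fargues and
Scholze.

\begin{cor}
\label{cor:coprime}
Let $\Gamma$ be a finite group of order prime to $p$ acting by automorphisms on a
connected reductive group $J$. Then $(J^\Gamma)^0$ is a Donkin subgroup of $J$.
\end{cor}

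\begin{proof}
The group $\Gamma$ is linearly reductive, so Theorem \ref{thm:centralizer} applies
with $G=J\rtimes\Gamma$.
\end{proof}

For several kinds of subgroup $\Gamma$, it is enough that the centralizer be
reductive.

\begin{cor}
\label{cor:reductive}
Let $\Gamma$ be a subgroup of $G$ such that $C_G(\Gamma)$ is reductive. Suppose that
one of the following holds:
\begin{itemize}
\item[(i)] $\Gamma$ is the closure of a cyclic group;
\item[(ii)] $G^0$ is simple, and no non-trivial element of $\Gamma$ induces an inner
automorphism of $G^0$.
\end{itemize}
Then $C_G(\Gamma)^0$ is a Donkin subgroup of $G^0$.
\end{cor}

\begin{proof}
In both cases $\Gamma$ is $G$-cr. For (i) this is a theorem of Guralnick and Malle,
see \cite[Thm.\ 3.1]{BHMR}, and for (ii) it is \cite[Cor.\ 4.5]{BHMR}.
\end{proof}

\section{Good characteristic}
\label{sec:good}

We return to connected $G$. For a homomorphism $\varphi\colon\SL_2\to G$, put
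\[
\lambda_\varphi(a)=\varphi\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},\qquad
u_\varphi=\varphi\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
e_\varphi=d\varphi\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
Thus $\varphi$ is optimal if the weights of $\lambda_\varphi$ on $\fg=\Lie(G)$ are at
most $2p-2$. This includes the trivial homomorphism. Suppose $p$ is good for $G$. We
use the following known facts.
\begin{itemize}
\item[(F1)] Every element of order $p$ in $G$ equals $u_\varphi$ for some optimal
$\varphi$. Every $e\in\fg$ with $e^{[p]}=0$ equals $e_\varphi$ for some optimal
$\varphi$. See \cite{Seitz}, \cite{Mc2}.
\item[(F2)] If $\varphi$ is optimal and non-trivial, then $e_\varphi\neq0$ and
$\lambda_\varphi$ is an associated cocharacter of $e_\varphi$ \cite{Seitz},
\cite{Mc2}. It is therefore optimal for the vector $e_\varphi$, for any choice of
norm \cite[\S3]{Mc1}.
\item[(F3)] If $G$ is $\GL_n$, or is simple and not of type $A$, then the centralizer
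schemes of elements of $G$ and of $\fg$ are smooth \cite[\S2]{Mc1}.
\end{itemize}
In (F1) and (F2) the isogeny type of $G$ does not matter, because homomorphisms from
$\SL_2$ lift to the simply connected cover of the derived group.

\begin{lem}
\label{lem:unipotent}
Suppose $p$ is good for $G\subseteq\GL(V)$, and let $\varphi\colon\SL_2\to G$ be
optimal and non-trivial. Then $\lambda_\varphi$ is optimal for the vector
$w=u_\varphi-1$ in the $G$-module $\End(V)$.
\end{lem}

\begin{proof}
Write $\lambda=\lambda_\varphi$. The component of $w$ of least $\lambda$-weight is
$e_\varphi$, and its weight is $2$. Let $0\neq\nu\in Y(G)$, and choose a maximal torus
$T$ of $G$ in $P_\lambda\cap P_\nu$. We may assume $\nu\in Y(T)$. Choose
$g\in U_\lambda$ with $g\cdot\lambda\in Y(T)$. The component of $w$ of least
$(g\cdot\lambda)$-weight is $g\cdot e_\varphi$. So each $T$-weight that occurs in
$g\cdot e_\varphi$ also occurs in $w$. By (F2),
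\[
\frac{m(w,\nu)}{\|\nu\|}\leq\frac{m(g\cdot e_\varphi,\nu)}{\|\nu\|}
\leq\frac{2}{\|\lambda\|}=\frac{m(w,\lambda)}{\|\lambda\|}.\qedhere
\]
\end{proof}

\begin{lem}
\label{lem:necessary}
Suppose $p$ is good for $G$. Then every Donkin homomorphism
$\psi\colon\SL_2\to G$ is optimal.
\end{lem}

\begin{proof}
Composing with the projections to the simple factors of the adjoint group, we may
assume $G$ is simple and adjoint. Let $G'$ be $\GL_n$ if $G$ has type $A_{n-1}$, and
the simply connected cover of $G$ otherwise. Lift $\psi$ to $G'$. If $M$ is a dual Weyl
module for $G'$, then some positive tensor power of $M$, twisted by a character, is a
good $G$-module. This power is good for $\SL_2$, and hence so is $M$, by Proposition
\ref{prop:powers}. So the lift is Donkin, and we may replace $G$ with $G'$. Then
$k[\fg]$ is a good $G$-module \cite[4.4]{AJ}. It follows that $k[\fg\oplus k^2]$ is a
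good $\SL_2$-module, where $k^2$ is the natural module.

Suppose $\psi$ is not optimal. Then $\fg$ contains a non-zero vector $y_0$ of
$\lambda_\psi$-weight less than $-(2p-2)$. We have $(\ad e_\psi)^p=0$. Let
$y=(\ad e_\psi)^jy_0$, where $j\leq p-1$ is maximal such that this vector is non-zero.
Then $[e_\psi,y]=0$, and $y$ has negative weight. Let $v\in k^2$ be a highest weight
vector.

A non-zero cocharacter $\nu$ of $\SL_2$ with $m(v,\nu)\geq0$ is conjugate, under the
upper triangular group, to a positive multiple of the standard one. It then satisfies
$m(y,\nu)<0$. By the Hilbert--Mumford theorem \cite[Thm.\ 1.4]{Kempf}, the
$\SL_2$-orbit of $(y,v)$ is closed.

The stabilizer scheme $K$ of $(y,v)$ lies in the upper unitriangular group
$\mathbb G_a$. It is non-trivial because $[e_\psi,y]=0$. It is finite because a vector of
negative weight is not fixed by $\mathbb G_a$. So $k[K]^*$ is a commutative local Artin
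algebra that is not a field, and $\HH^i(K,k)\neq0$ for all $i$. On the other hand,
$k[\SL_2/K]$ is a quotient of $k[\fg\oplus k^2]$. By Corollary \ref{cor:finite} and
\eqref{eq:shapiro}, we have $\HH^i(K,k)=0$ for large $i$, a contradiction.
\end{proof}

\begin{thm}
\label{thm:good}
Let $f\colon H\to G$ be a homomorphism, and suppose $p$ is good for $H$ and $G$. Then
$f$ is Donkin if and only if $f\circ\varphi$ is optimal for every optimal
$\varphi\colon\SL_2\to H$. In particular, a homomorphism $\SL_2\to G$ is Donkin if and
only if it is optimal.
\end{thm}

\begin{proof}
Suppose first that the condition on optimal homomorphisms holds. It then holds over
every algebraically closed extension $k'$ of $k$. Indeed, it only involves
$\lambda_\varphi$. Given $\varphi$ over $k'$, we may conjugate it so that
$\lambda_\varphi$ is defined over $k$. Then $\varphi$ is defined over a finitely
generated $k$-algebra, and specializing at a $k$-point leaves $\lambda_\varphi$
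unchanged. So it suffices to verify the hypothesis of Theorem \ref{thm:criterion} over
$k$.

Let $U$ be a maximal connected unipotent subgroup of $H$, and let $K$ be a non-trivial
subgroup scheme of $U$. Take a central series of $U$ with factors $\mathbb G_a$. The
smallest non-trivial intersection of $K$ with a term of this series is central in $K$ and
embeds in $\mathbb G_a$. Hence $K$ centralizes an element $c$ which is either a point of
order $p$ in $K(k)$, or a non-zero element of $\Lie(K)$ with $c^{[p]}=0$.

Let $\widetilde H$ be the simply connected cover of the derived group of $H$. We identify
$U$ with the corresponding subgroup of $\widetilde H$. By (F1), there is an optimal
$\varphi\colon\SL_2\to\widetilde H$ such that $c$ is $u_\varphi$ or $e_\varphi$. Put
$\lambda=\lambda_\varphi$. Let $H'$ be obtained from $\widetilde H$ by replacing each factor
$\SL_n$ with $\GL_n$. By (F3), the centralizer scheme of $c$ in $H'$ is smooth. Its
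$k$-points lie in $P_\lambda(H')$, by (F2), Lemma \ref{lem:unipotent} and Theorem
\ref{thm:kempf}. Therefore $K\subseteq P_\lambda(\widetilde H)$.

Now regard $\varphi$ and $\lambda$ as maps into $H$. We have $K\subseteq P_\lambda(H)$, and
$c$ lies in $K\cap U_\lambda(H)$ or in its Lie algebra. This proves condition (i) of
Theorem \ref{thm:criterion}. Let $w$ be $u_\varphi-1$ or $e_\varphi$, according as $c$ is
$u_\varphi$ or $e_\varphi$. If $K\subseteq P_\nu(H)$, then $m(w,\nu)\geq0$. So $\lambda$
controls $K$ in $H$, by Lemma \ref{lem:control}. By assumption $f\circ\varphi$ is optimal.
If it is non-trivial, then the same argument shows that $f\circ\lambda$ controls $f(K)$ in
$G$. If it is trivial, then $f\circ\lambda=0$ and this is obvious. So condition (ii) holds,
and $f$ is Donkin.

A non-trivial optimal homomorphism $\SL_2\to\SL_2$ is an automorphism. Thus what we have
proved shows that, in good characteristic, all optimal homomorphisms from $\SL_2$ are
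Donkin. Conversely, suppose now that $f$ is Donkin, and let $\varphi\colon\SL_2\to H$ be
optimal. Then $f\circ\varphi$ is a composite of Donkin homomorphisms. It is optimal by
Lemma \ref{lem:necessary}.
\end{proof}

\section{Homogeneous spaces}
\label{sec:homogeneous}

The proof of Theorem C combines Proposition \ref{prop:powers} with an induction over Levi
subgroups.

\begin{lem}
\label{lem:levi}
Let $H$ be semisimple. Let $M$ be a finite-dimensional $H$-module that is good for every
proper Levi subgroup of $H$. Then $M\otimes\nabla(\omega)$ is good for all but finitely many
dominant weights $\omega$.
\end{lem}

\begin{proof}
Choose $c$ such that $\langle\chi,\alpha^\vee\rangle\geq-c$ for all weights $\chi$ of $M$ and
all simple roots $\alpha$. For all but finitely many $\omega$, there is a simple root $\alpha$
with $\langle\omega,\alpha^\vee\rangle\geq c$. Let $L$ be the standard Levi subgroup obtained by
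omitting $\alpha$. Let $Q$ be the parabolic subgroup generated by $L$ and the negative root
groups. Then
\[
M\otimes\nabla(\omega)=\ind_Q^H(M\otimes\nabla_L(\omega)).
\]
The weights of $Z(L)^0$ define a $Q$-stable filtration of $M$. Its factors are $L$-summands of
$M$ on which $R_u(Q)$ acts trivially. So $M\otimes\nabla_L(\omega)$ has a $Q$-stable filtration
with factors of the form $\nabla_L(\mu)$. Every weight of $\nabla_L(\omega)$ has pairing at
least $c$ with $\alpha^\vee$, so each $\mu$ is dominant for $H$. Kempf's vanishing theorem
\cite[II.4.5]{Jantzen} now gives a filtration of $M\otimes\nabla(\omega)$ with factors
$\nabla(\mu)$.
\end{proof}

\begin{thm}
\label{thm:homogeneous}
Let $H$ be a connected reductive subgroup of $G$. The following are equivalent:
\begin{itemize}
\item[(i)] $H$ is a Donkin subgroup of $G$;
\item[(ii)] $k[G/H]$ is a good $G$-module;
\item[(iii)] $\gfd_Gk[G/H]$ is finite.
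\end{itemize}
\end{thm}

\begin{proof}
The variety $G/H$ is affine. By \eqref{eq:shapiro}, (i) implies (ii), and clearly (ii) implies
(iii). We prove that (iii) implies (i) by induction on $\dim H$.

First we show that (iii) passes to certain reductive subgroups $L$ of $H$. Suppose $Y$ is an
affine $G$-variety with $k[Y]$ good, and $y\in Y$ is an $L$-fixed point for which the orbit map
$H/L\to Y$ is finite. Then the morphism
\[
G/L\to G/H\times Y,\qquad gL\mapsto(gH,gy),
\]
is finite. Indeed, after the faithfully flat base change $G\to G/H$ it becomes the map
$G\times H/L\to G\times Y$, $(g,hL)\mapsto(g,ghy)$. So $L$ satisfies (iii), by \eqref{eq:subadd}
and Corollary \ref{cor:finite}.

This applies to every Levi subgroup $L$ of $H$: take $Y=G$ with the conjugation action, and let
$y\in H$ be semisimple with $C_H(y)^0=L$. It also applies to the derived group $L$ of $H$. Here
we put $J=C_G(Z(H)^0)$, and take $Y=G/[J,J]$ with its base point $y$. The algebra $k[Y]$ is good
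because $[J,J]$ is a Donkin subgroup. The orbit map is finite because $H/L\to J/[J,J]$ is a
homomorphism of tori with finite kernel.

If $H$ is not semisimple, then its derived group is Donkin by induction, and hence so is $H$. So
assume $H$ is semisimple. By induction, its proper Levi subgroups are Donkin in $G$. Let $M$ be a
dual Weyl module for $G$, and suppose $d=\gfd_HM>0$. Let $\Omega$ be the set of dominant weights
$\omega$ of $H$ for which $M\otimes\nabla_H(\omega)$ is not good. It is finite by Lemma
\ref{lem:levi}. Each $\ind_H^G\nabla_H(\omega)$ is a finitely generated $k[G/H]$-module. So by
Corollary \ref{cor:finite}, there is $b$ with $\gfd_G\ind_H^G\nabla_H(\omega)\leq b$ for all
$\omega\in\Omega$.

Choose $m$ with $md>b$. By Proposition \ref{prop:powers}, there is $\omega$ such that
\[
\HH^{md}(H,M^{\otimes m}\otimes\nabla_H(\omega))\neq0.
\]
If $\omega\notin\Omega$, then \eqref{eq:subadd} gives
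$\gfd_H(M^{\otimes m}\otimes\nabla_H(\omega))\leq(m-1)d$, which is impossible. So
$\omega\in\Omega$. By \eqref{eq:shapiro}, the displayed group equals
$\HH^{md}(G,M^{\otimes m}\otimes\ind_H^G\nabla_H(\omega))$. This is zero, since $M^{\otimes m}$
is good for $G$ and $md>b$. The contradiction shows that $d=0$.
\end{proof}

\section{Examples}
\label{sec:ex}

We finish with three illustrations. The first concerns bad characteristic, where Theorem B does
not apply.

\begin{exmp}
Let $p=3$, let $G=\Aut(D_4)$, and let $\sigma$ be the triality graph automorphism. Then
$\langle\sigma\rangle$ is unipotent, but it is $G$-cr, and its connected centralizer has type $G_2$
\cite[Prop.\ 4.1]{BHMR}. So this $G_2$ is a Donkin subgroup of $D_4$. Corollary
\ref{cor:reductive} applies in the same way to $F_4\subseteq E_6$ for $p=2$, and to all the other
pairs in Brundan's conjecture.

For a further supply of examples, let $G$ be connected and let $L$ be a Levi subgroup. A subgroup
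$\Gamma$ of $L$ that lies in no proper parabolic subgroup of $L$ is $G$-cr
\cite[Cor.\ 3.22]{BMR}. Hence $C_G(\Gamma)^0$ is a Donkin subgroup, for instance when $G=E_8$ and
$p\in\{2,3,5\}$.
\end{exmp}

\begin{exmp}
Suppose $p$ is good for $H$, and let $V$ be a finite-dimensional $H$-module. By Theorem
\ref{thm:good}, the map $H\to\GL(V)$ is Donkin if and only if the weights of $\lambda_\varphi$ on
$V$ are less than $p$ for all optimal $\varphi\colon\SL_2\to H$. When this holds, all symmetric and
exterior powers of $V$ are good.

Take $H=\GL_a\times\GL_b$ and $V=k^a\otimes k^b$, where $a,b\geq2$. The largest weight that occurs
is $\min(a,p)+\min(b,p)-2$. So the tensor product homomorphism $\GL_a\times\GL_b\to\GL_{ab}$ is
Donkin exactly when $a+b\leq p+1$.
\end{exmp}

\begin{exmp}
Let $H$ be simple with Coxeter number $h$, and suppose $p\geq h$. Let $2\rho^\vee$ be the sum of
the positive coroots. A regular nilpotent element has trivial $p$th power, and it gives an optimal
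$\varphi$ with $\lambda_\varphi=2\rho^\vee$. For every optimal $\varphi$, the dominant conjugate of
$\lambda_\varphi$ has pairing at most $2$ with each simple root. Hence $H\to\GL(V)$ is Donkin if and
only if
\[
\langle\chi,2\rho^\vee\rangle<p\quad\text{for all weights $\chi$ of $V$.}
\]
This is the low height condition that appears in Serre's semisimplicity theorems
\cite[\S5]{Serre}. For the adjoint representation it reads $p\geq2h-1$.
\end{exmp}

\begin{thebibliography}{99}

\bibitem{AH} P.~N. Achar, W. Hardesty, \emph{Nilpotent centralizers and good filtrations},
preprint (2021).

\bibitem{AJ} H.~H. Andersen, J.~C. Jantzen, \emph{Cohomology of induced representations for
algebraic groups}, Math. Ann. \textbf{269} (1984), 487--525.

\bibitem{BHMR} M. Bate, S. Herpel, B. Martin, G. R\"ohrle, \emph{$G$-complete reducibility in
non-connected groups}, Proc. Amer. Math. Soc. \textbf{143} (2015), 1085--1100. Numbering refers to
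the 2013 arXiv version.

\bibitem{BMR} M. Bate, B. Martin, G. R\"ohrle, \emph{A geometric approach to complete
reducibility}, Invent. Math. \textbf{161} (2005), 177--218.

\bibitem{Br} J. Brundan, \emph{Dense orbits and double cosets}, in: Algebraic groups and their
representations, Kluwer, 1998, 259--274.

\bibitem{CGP} B. Conrad, O. Gabber, G. Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge
University Press, 2015.

\bibitem{Do} S. Donkin, \emph{Rational representations of algebraic groups}, Lecture Notes in
Math. 1140, Springer, 1985.

\bibitem{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence},
arXiv:2102.13459.

\bibitem{FP} E.~M. Friedlander, B.~J. Parshall, \emph{Cohomology of Lie algebras and algebraic
groups}, Amer. J. Math. \textbf{108} (1986), 235--253.

\bibitem{Gr} F.~D. Grosshans, \emph{Algebraic homogeneous spaces and invariant theory}, Lecture
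Notes in Math. 1673, Springer, 1997.

\bibitem{HM} C. Hague, G. McNinch, \emph{Some good-filtration subgroups of simple algebraic
groups}, J. Pure Appl. Algebra \textbf{217} (2013), 2400--2413.

\bibitem{Jantzen} J.~C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math.
Soc., 2003.

\bibitem{vdK} W. van der Kallen, \emph{Steinberg modules and Donkin pairs}, Transform. Groups
\textbf{6} (2001), 87--98.

\bibitem{Kempf} G.~R. Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108}
(1978), 299--316.

\bibitem{Ma} O. Mathieu, \emph{Filtrations of $G$-modules}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{23} (1990), 625--644.

\bibitem{MO} V. Mazorchuk, S. Ovsienko, \emph{Finitistic dimension of properly stratified
algebras}, Adv. Math. \textbf{186} (2004), 251--265.

\bibitem{Mc1} G.~J. McNinch, \emph{Nilpotent orbits over ground fields of good characteristic},
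Math. Ann. \textbf{329} (2004), 49--85.

\bibitem{Mc2} G.~J. McNinch, \emph{Optimal $\SL(2)$-homomorphisms}, Comment. Math. Helv.
\textbf{80} (2005), 391--426.

\bibitem{Quillen} D. Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of
Math. \textbf{94} (1971), 549--572.

\bibitem{Seitz} G.~M. Seitz, \emph{Unipotent elements, tilting modules, and saturation}, Invent.
Math. \textbf{141} (2000), 467--502.

\bibitem{Serre} J-P. Serre, \emph{Compl\`ete r\'eductibilit\'e}, S\'eminaire Bourbaki, Exp.\ 932,
Ast\'erisque \textbf{299} (2005), 195--217.

\bibitem{TvdK} A. Touz\'e, W. van der Kallen, \emph{Bifunctor cohomology and cohomological finite
generation for reductive groups}, Duke Math. J. \textbf{151} (2010), 251--278.

\end{thebibliography}

\end{document}
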